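# Slice surfaces that cannot be replaced by ribbon surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the slice–ribbon conjecture does not extend from discs to general surfaces. For every $N$ there is a link in $S^3$ bounding a smooth surface in $B^4$, with planar components, whose Euler characteristic exceeds that of every ribbon surface for the link by at least $N$. The gap persists if virtual ribbon surfaces or locally flat homotopy-ribbon surfaces are allowed. In the topological category we obtain knots: the homotopy-ribbon genus can exceed the four-genus by an arbitrary amount.

## 1. Introduction

Links are oriented. Surfaces bounded by links are compact, oriented, properly embedded and locally flat, and have no closed components. A smooth surface $F\subset B^4$ with boundary $L$ is *ribbon* if it is described by a movie that starts at $L$ and uses saddles and deaths but no births. A surface is *homotopy-ribbon* if $\pi_1(S^3\setminus L)\to\pi_1(B^4\setminus F)$ is onto. Ribbon surfaces are homotopy-ribbon.

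Fox [Fo] asked whether every slice knot is ribbon. More generally, one can ask whether births ever help to make a surface simpler. This question has several standard forms.

* Let $\chi_s(L)$ and $\chi_r(L)$ be the largest Euler characteristics of a smooth surface and of a ribbon surface for $L$ (see [St]). Is $\chi_s=\chi_r$?
* For knots, is the smooth four-genus equal to the ribbon genus? Is the topological four-genus $g_4^{\rm top}$ equal to the least genus $g_{hr}$ of a homotopy-ribbon surface?
* Are births ever needed for virtual links, where the movie may use virtual Reidemeister moves [Ka]? For discs this is raised in [BCG].

**Previous results.** Fox's conjecture holds for two-bridge knots (Lisca [Lis]), and $\chi_s=\chi_r$ for quasipositive links (Rudolph [Rud]). There are candidate counterexamples, such as those of Gompf, Scharlemann and Thompson [GST]. There are also ribbon obstructions not known to obstruct sliceness, due to Casson and Gordon [CG2], Eisermann [Ei], and Park and Powell [PP]. To my knowledge, no counterexample to any of the equalities above was known. The smooth genus question is recorded as open in October 2026 in [DHJM, §2.2.2].

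Kawauchi [Kaw] asserts that every smooth surface can be replaced by a homeomorphic ribbon surface with the same boundary. Theorem A below contradicts that assertion.

**Results.** We treat classical and virtual surfaces together. Place $L$ in $S^2\times(0,1)$. A virtual surface for $L$ is a surface $F\subset M\times(0,1)$ with boundary $L$, where $M$ is a compact connected oriented $3$-manifold with $\partial M=S^2$. Put
$$\pi(F)=\pi_1(M\times I\setminus F)\big/\langle\!\langle\pi_1(M\times 1)\rangle\!\rangle .$$
Call $F$ *homotopy-ribbon* if the group of $L$ maps onto $\pi(F)$. For $M=B^3$ this is the classical notion. Virtual movies without births give such surfaces (§4.1).

**Theorem A.** *For every $N\ge1$ there are a link $L\subset S^3$ and a smooth surface $F\subset B^4$ bounded by $L$, with all components planar, such that*
$$\chi(F')\le\chi(F)-N$$
*for every homotopy-ribbon surface $F'$ for $L$ in any $M\times I$. In particular $\chi_s-\chi_r$ is unbounded, for classical links and for virtual links.*

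**Theorem B.**

1. *There is an integer $g_0$ such that for every $N\geq 1$ some knot $K\subset S^3$ satisfies*
$$g_4^{\rm top}(K)\le Ng_0,\qquad g_{hr}(K)\ge N(g_0+1).$$
2. *Some link bounds a locally flat connected planar surface in $B^4$, but no homotopy-ribbon connected planar surface in $B^4$.*

These theorems do not settle Fox's problem for discs, or the smooth genus question for knots. The proof of Theorem A is elementary. Theorem B uses Freedman's work.

**Method.** Rushworth [Rus] obtains obstructions for virtual links from colourings that persist through a concordance. We use colourings by the nine points of the affine plane over $\mathbb F_3$. They lift to a central extension that records area. On a ribbon surface, a colouring that spans the plane must already span it on the boundary.

The key step, in §3, finds a subgroup of a free group on which no spanning colouring respects conjugacy in the ambient group. We then build these conjugacies into a link, using extra components in §4 and satellite operations in §5.

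## 2. A group of order 54

Let $V=\mathbb F_3^2$, with determinant form $\omega$. The Heisenberg group is $E=V\times\mathbb F_3$, with product
$$(v,s)(w,t)=(v+w,\ s+t+\omega(v,w)).$$
It has exponent $3$ and centre $Z=0\times\mathbb F_3$. Let $\sigma(v,s)=(-v,s)$ and $G=E\rtimes\langle\sigma\rangle$.

The quotient $D=G/Z$ is the group of maps $y\mapsto\pm y+v$ of $V$. We write $\bar g$ for the image of $g$ in $D$, and identify translations with vectors. The involutions of $G$ are the nine elements $r_p=(2p,0)\sigma$, and $\bar r_p$ is the *reflection* $y\mapsto 2p-y$. The following facts follow directly from the product formula.

* **(G1)** We have $gr_pg^{-1}=r_{\bar g(p)}$. A set of involutions $r_p$ generates $G$ exactly when the points $p$ do not lie on an affine line. In that case their pairwise products generate $E$.
* **(G2)** Two elements of $E$ commute exactly when their images in $V$ are linearly dependent. The centralizer of $E$ in $G$ is $Z$.
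* **(G3)** The element $r_pr_q$ has image $2(p-q)$, and conjugation by $r_p$ or $r_q$ inverts it. For fixed $p$, an element of $E$ inverted by $r_p$ is determined by its image in $V$.
* **(G4)** A linear map $\lambda:V\to V$ induces an endomorphism of $G$, given by $(v,s)\mapsto(\lambda v,(\det\lambda)s)$ and $\sigma\mapsto\sigma$. It sends $r_p$ to $r_{\lambda p}$.

Call $g,g'\in E$ *compatible* if
$$\bar g=\pm\bar g'\qquad\text{and}\qquad (g=1\iff g'=1).$$
Elements of $E$ that are conjugate in $G$ are compatible.

## 3. The algebraic obstruction

Let $\Pi$ be the free group on $a,b,c$. A *meridian* of $\Pi$ is a conjugate of $a$, $b$ or $c$. For a subgroup $H$, let $H^0$ denote its subgroup of elements of total exponent sum zero.

**Proposition 1.** *There is a finite set $S$ of meridians, containing $b$, $c$ and a conjugate of $a$, such that $H=\langle S\rangle$ has no surjection $\varphi:H\to G$ with both of the following properties:*

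* *$\varphi$ sends every element of $S$ to an involution;*
* *$\varphi(h)$ and $\varphi(h')$ are compatible whenever $h,h'\in H^0$ are conjugate in $\Pi$.*

*Proof.* Let $\Pi$ act on $\mathbb Z/3$ by $a(i)=2-i$ and $b(i)=c(i)=-i$. Each meridian has exactly one fixed point, which we call its *type*. Let $\Pi_0$ be the stabilizer of $0$. If $x$ is a meridian of type $0$, so is
$$x'=(ax)\,a\,(ax)^{-1}.$$
Every meridian of type $0$ is $\Pi_0$-conjugate to an element of $S_0=\{b,c,b'\}$.

Fix a free basis $T$ of $\Pi_0$. It is finite, since $\Pi_0$ has index $3$. Using word length in $T$, put
$$S_j=\{wmw^{-1}: m\in S_0,\ w\in\Pi_0,\ |w|\le j\}.$$
We take $S=S_R$, with $R\ge3$ and $R>|m|$ for $m\in S_0$. Steps 2–5 apply $\varphi$ to products of finitely many specified meridians of type $0$. These meridians do not depend on $\varphi$ or $R$, and we take $R$ so large that they all lie in $S_R$.

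Suppose $\varphi$ exists. Write $\varphi(m)=r_{f(m)}$ for $m\in S$. After conjugating $\varphi$, assume $f(b)=0$.

**Step 1. The map $\bar\varphi$ extends to a homomorphism $\theta:\Pi_0\to D$.**

Let $\tau\in T^{\pm1}$. The homomorphisms $h\mapsto\bar\varphi(h)$ and $h\mapsto\bar\varphi(\tau h\tau^{-1})$ from $\langle S_{R-1}\rangle^0$ to $V$ agree pointwise up to sign. A group is not the union of two proper subgroups, so one sign works for all $h$. Taking $h=mb^{-1}$, we obtain $\theta_\tau\in D$ with
$$f(\tau m\tau^{-1})=\theta_\tau f(m)\qquad(m\in S_{R-1}).$$

Suppose $f(S_1)$ lies on a line $\ell$. Each $\theta_\tau\ell$ is parallel to $\ell$ and contains $\theta_\tau f(b)\in\ell$, so it equals $\ell$. By induction $f(S_R)\subset\ell$, contradicting surjectivity. Hence $f(S_1)$ affinely spans $V$.

It follows that $\theta_{\tau^{-1}}=\theta_\tau^{-1}$. The $\theta_\tau$ therefore define a homomorphism $\theta:\Pi_0\to D$, and
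$$f(wmw^{-1})=\theta(w)f(m)\qquad(m\in S_j,\ j+|w|\le R).$$
For $m\in S_0$ and $n\in S_1$ we get $\theta(m)f(n)=f(mnm^{-1})=\bar\varphi(m)f(n)$. So $\theta=\bar\varphi$ on $S_0$. The last displayed formula then gives $\theta=\bar\varphi$ on $S_R$, and hence on $H$.

For every meridian $x$ of type $0$, we now define $f(x)$ to be the centre of the reflection $\theta(x)$.

**Step 2. The map $\theta$ kills the square of every meridian.**

Squares of meridians act trivially on $\mathbb Z/3$, so they lie in $\Pi_0$. The claim is clear for type $0$. Conjugation by $b$ exchanges types $1$ and $2$. A meridian of type $2$ has the form $gng^{-1}$ with $n\in aS_0a^{-1}$ and $g(2)=2$, and one of $g,gn$ lies in $\Pi_0$. So it suffices to treat $n=ama^{-1}$ with $m\in S_0$.

Let $h=m_1m_2^{-1}$ with $m_1,m_2\in S_1$. This element acts trivially on $\mathbb Z/3$. Both
$$z=(n^2hn^{-2})h^{-1}\qquad\text{and}\qquad a^{-1}za=m^2\,(a^{-1}hnh^{-1}a)^{-2}$$
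lie in $H^0$. The second is a product of squares of elements of $S^{\pm1}$, so $\varphi$ kills it. By compatibility, $\varphi(z)=1$.

Let $g\in G$ lift $\theta(n^2)$. By (G1), $\varphi(z)=g\varphi(h)g^{-1}\varphi(h)^{-1}$. The elements $\varphi(h)$ generate $E$, so $g\in Z$ by (G2). Thus $\theta(n^2)=1$.

**Step 3. For $k=acb^{-1}a^{-1}$, the map $\theta(k)$ is a translation.**

Let $h=(m_1m_2^{-1})^2$ with $m_1,m_2\in S_1$ and $f(m_1)\ne f(m_2)$. Both $k$ and $h$ act trivially on $\mathbb Z/3$. So $[k,h]$ and its conjugate $[cb^{-1},a^{-1}ha]$ both lie in $H^0$.

The elements $\theta(cb^{-1})$ and $\theta(a^{-1}ha)$ are translations, the latter because it is a square. Hence $\theta$ kills the second commutator, and by compatibility it kills the first. Thus $\theta(k)$ commutes with the nonzero translation $\theta(h)$, so it is a translation.

**Step 4. Coordinates.**

Let $\Pi$ act on $\Pi\times_{\Pi_0}V$, where $\Pi_0$ acts on $V$ through $\theta$. By Step 2, meridians act as involutions. Identify this set with $\mathbb Z/3\times V$ by
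$$(0,y)=[1,y],\qquad (2,y)=[a,y],\qquad (1,y)=[ba,y].$$
Put $\alpha=f(b')$ and $\beta=f(c)$, and let $\gamma$ be the translation vector of $\theta(k)$. Modulo squares of meridians, $a^{-1}cba=k$ and $a^{-1}b^{-1}aba=b'$. The action is therefore
$$\begin{array}{lll}
a:&(1,y)\mapsto(1,2\alpha-y),&(0,y)\leftrightarrow(2,y),\\
b:&(0,y)\mapsto(0,-y),&(1,y)\leftrightarrow(2,y),\\
c:&(0,y)\mapsto(0,2\beta-y),\quad&(1,y)\leftrightarrow(2,y+\gamma).
\end{array}$$
It preserves $\mathbb Z/3\times\operatorname{span}(\alpha,\beta,\gamma)$. Since $\theta$ is onto,
$$\operatorname{span}(\alpha,\beta,\gamma)=V.\tag{1}$$

Suppose a meridian $x$ of type $0$ acts by $(1,y)\leftrightarrow(2,y+t(x))$, and write $P(x)=(f(x),t(x))$. Composing the maps, and computing modulo $3$, gives
$$P(x')=\big(\alpha+t(x),\ \alpha-f(x)-t(x)\big),\qquad P(x_1x_2x_1^{-1})=-P(x_1)-P(x_2).$$
In particular $x_*=(bc'c)\,b'\,(bc'c)^{-1}$ has $P(x_*)=P(c')-P(c)-P(b')$. Put $e=\gamma-\beta$ and $d(x)=f(x')-f(x)$. We obtain the following table.

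| $x$ | $b$ | $c$ | $bcb^{-1}$ | $x_*$ |
|---|---|---|---|---|
| $f(x)$ | $0$ | $\beta$ | $-\beta$ | $e$ |
| $t(x)$ | $0$ | $\gamma$ | $-\gamma$ | $e$ |
| $d(x)$ | $\alpha$ | $\alpha+e$ | $\alpha-e$ | $\alpha$ |

**Step 5. If $x_1,x_2$ are in the table and $d(x_1)=\pm d(x_2)$, then $d(x_1)$ and $f(x_1)-f(x_2)$ are linearly dependent.**

Let $u_x=x'x^{-1}=axax^{-1}a^{-1}x^{-1}$. Regrouping this word gives
$$v_x:=(ab)\,u_x\,(ab)^{-1}=b'\,\hat x^{-1},\qquad\text{where }\hat x=(abxa)\,x\,(abxa)^{-1}.$$
The meridian $\hat x$ has type $0$, so both $u_x$ and $v_x$ lie in $H^0$.

Suppose $d(x_1)=\varepsilon d(x_2)$ with $\varepsilon=\pm1$. Then $\bar\varphi(u_{x_1}u_{x_2}^{-\varepsilon})=0$, and compatibility gives $\bar\varphi(v_{x_1}v_{x_2}^{-\varepsilon})=0$. Both $\varphi(v_{x_1})$ and $\varphi(v_{x_2})^\varepsilon$ are inverted by $\varphi(b')$, so they are equal by (G3). Compatibility now gives $\varphi(u_{x_1})=\varphi(u_{x_2})^\varepsilon$.

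This element is inverted by both $\varphi(x_1)$ and $\varphi(x_2)$, so it commutes with their product. The claim follows from (G2).

**Conclusion.** Step 5 for $b$ and $x_*$ shows that $\alpha$ and $e$ are linearly dependent. By (1), they span a line through $0$ that does not contain $\beta$. At least two of the three vectors $\alpha$, $\alpha+e$, $\alpha-e$ are nonzero, and those two agree up to sign. The corresponding values of $f$ differ by $\pm\beta$, which is not on the line. This contradicts Step 5. ∎

Let $\Phi$ be the abstract free group on the set $S$, with its natural map to $\Pi$.

**Corollary 2.** *There are finitely many pairs $(w_i,w_i')$ of words in $\Phi$, all of exponent sum zero, such that:*

1. *$w_i$ and $w_i'$ have conjugate images in $\Pi$;*
2. *for every surjection $\psi:\Phi\to G$ sending $S$ to involutions, $\psi(w_i)$ and $\psi(w_i')$ are incompatible for some $i$.*

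*Proof.* There are finitely many such $\psi$, and we choose one pair for each. If $\psi$ factors through $H$, Proposition 1 supplies the pair. Otherwise take $(w,1)$, where $w$ maps trivially to $\Pi$ and $\psi(w)\ne1$. ∎

By adding the pairs $(mb^{-1},mb^{-1})$ for $m\in S$, we arrange that every element of $S$ occurs as a letter.

## 4. Proof of Theorem A

### 4.1 Groups of surfaces

We first check that virtual ribbon surfaces are homotopy-ribbon. A virtual movie gives a surface $F\subset M\times I$ with a generic projection to $M$ [CKS]. The complement of the set of points on or below $F$ retracts upward onto $M\times1$. Hence $\pi(F)$ is generated by the Wirtinger meridians of the arcs in the frames of the movie. Across a virtual Reidemeister move, a saddle or a death, the new meridians are words in the old ones. So if there are no births, the meridians of the first frame generate $\pi(F)$.

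A *colouring* of a link or surface is a homomorphism from its group to $G$ that sends meridians to involutions. Let $Y(F)$ be the union of the exterior of $F$ in $M\times I$ with the cone on $M\times1$, so that $\pi_1Y(F)=\pi(F)$. Here we use that locally flat surfaces have normal bundles [FQ, §9.3].

**Lemma 3.**

1. *$H_1Y(F)$ is free abelian on the meridians of the components of $F$. The group $H_2Y(F)$ is generated by the normal tori over curves generating $H_1F$.*
2. *The boundaries of distinct components of $F$ have linking number zero.*
3. *Every homomorphism $\pi(F)\to D$ sending meridians to reflections lifts to a colouring.*

*Proof.* The union of $M\times I$ with the cone is contractible. Excision and the Thom isomorphism give $H_jY(F)\cong H_{j-1}F$ for $j\ge1$, which proves (1). For (2), if $F_1$ and $F_2$ are distinct components, then $\partial F_2$ is null-homologous in $Y(F_1)$.

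For (3), the obstruction to lifting lies in $H^2(Y(F);\mathbb F_3)=\operatorname{Hom}(H_2Y(F),\mathbb F_3)$. A reflection generates its own centralizer in $D$. So the group of each normal torus has image of order two, over which the extension splits. The obstruction therefore vanishes. Multiplying a lift by a suitable homomorphism $\pi(F)\to Z$ makes the meridians map to involutions. ∎

**Lemma 4.** *If $F$ consists of three planar surfaces and $\partial F$ is an unlink, then $F$ has a surjective colouring.*

*Proof.* Put $\pi=\pi(F)$. By Lemma 3, $H_1\pi=\mathbb Z^3$, and $H_2Y(F)$ is generated by the boundary tori of the unlink. The unlink group is free and $H_2Y(F)\to H_2\pi$ is onto, so $H_2\pi=0$.

Take a $K(\pi,1)$ with one vertex, $n$ edges and $m$ two-cells. Consider its chain complex over $\mathbb F_3[t^{\pm1}]$, with every meridian acting as $t$. At $t=1$, the map $\partial_2$ has rank $n-3$ and $\partial_3$ has rank $m-n+3$.

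Specialization cannot increase rank. So over $\mathbb F_3(t)$ the map $\partial_3$ has rank at least $m-n+3$, and $\partial_2$ has rank at most $n-3$. Hence at $t=-1$ the map $\partial_2$ has rank at most $n-3$, while $\partial_1$ has rank $1$. The first cohomology of $\pi$ with these sign coefficients therefore has dimension at least $2$.

Two independent classes define a homomorphism $\pi\to D$ sending meridians to reflections. It is onto. Otherwise its image would preserve an affine line, and a nontrivial combination of the two cocycles would be a coboundary. Lift it by Lemma 3(3). The lift is onto by (G1). ∎

### 4.2 A surface with no homotopy-ribbon replacement

Let $O\subset S^4$ be the trivial link of three $2$-spheres, with group $\Pi$. For each $m\in S$, choose an arc from the base point to $O$ that determines the meridian $m$. We may take these arcs to form an embedded star meeting $O$ only at its tips.

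Delete an open regular neighbourhood of the star. What remains is a standard $B^4$ containing three planar surfaces, with union $F_O$. Their boundary is an unlink $U$, and the map from the group of $U$ to $\pi(F_O)$ is $\Phi\to\Pi$.

Choose disjoint knots $\eta_i,\eta_i'\subset S^3\setminus U$ representing $w_i$ and $(w_i')^{-1}$. By Corollary 2(1), each pair bounds a generically immersed annulus in $B^4\setminus F_O$.

Delete a small ball about each double point of this family of annuli. Delete also a tube joining each such ball to $S^3$ and missing all the surfaces. The ambient manifold is again a standard $B^4$. The boundary link gains one split Hopf link for each double point, and the annuli become disjoint embedded planar surfaces. Let $F_*$ be their union with $F_O$, and let $L_*=\partial F_*$.

Call the boundary of a component of $F_*$ a *block* of $L_*$.

**Proposition 5.** *Let $F'$ be a homotopy-ribbon surface for a link containing $L_*$ as a sublink. Then some block of $L_*$ is not the boundary of a planar component of $F'$.*

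*Proof.* Suppose every block is. Let $F_O'$ be the union of the three components bounded by $U$. Forgetting components induces a surjection $\pi(F')\to\pi(F_O')$, so $\Phi\to\pi(F_O')$ is onto. By Lemma 4 we obtain a surjection
$$\psi:\Phi\to\pi(F_O')\to G$$
sending $S$ to involutions.

The block containing $\eta_i$ consists of $\eta_i$, $\eta_i'$ and some components of the Hopf links. The latter are null-homotopic in the complement of $U$. This block bounds a planar surface disjoint from $F_O'$, so $w_i$ and $w_i'$ are conjugate in $\pi(F_O')$. Thus $\psi(w_i)$ and $\psi(w_i')$ are compatible for all $i$, contradicting Corollary 2. ∎

### 4.3 Forcing the topology of the surface

Let $L_1$ be the split union of $N$ copies of $L_*$. It bounds the union $F_1$ of $N$ copies of $F_*$. Suppose $L_1$ has $l$ components and $p$ blocks, and put $\Lambda=N+2l$.

Choose a root component in each block, and list all the other components as $K_1,K_2,\dots$. Set $n(K_i)=2^i\Lambda$, and define $n$ on the roots so that it sums to zero on each block. The sum of $n$ over a set of components has the form $\Lambda\sum\varepsilon_i2^i$ with $\varepsilon_i\in\{0,\pm1\}$. Its absolute value is therefore at least $\Lambda$, unless the set is a union of blocks.

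Around each component $K$ add $|n(K)|$ small meridional circles, oriented according to the sign of $n(K)$. Let $L$ be the resulting link, and let $2q$ be the number of added circles. Within each block, pair the positive circles with the negative ones. Join each pair by the normal tube over an arc in $F_1$, using distinct radii for distinct tubes. This gives a smooth surface $F$ for $L$ with $p+q$ planar components.

Let $F'$ be a homotopy-ribbon surface for $L$, and suppose that $\kappa=\chi(F)-\chi(F')<N$. Call a component of $F'$ *large* if its boundary meets $L_1$, and *small* otherwise. Let there be $p'$ large and $q'$ small components. Let $g$ be the total genus of $F'$, and let $j$ be the number of added circles lying on large components.

By Lemma 3(2), a small component has linking number zero with each large component $Q$. So its boundary contains equally many positive and negative circles around $\partial Q\cap L_1$. It follows that
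$$j\ge\sum_{Q\text{ large}}\Big|\sum_{K\subset\partial Q\cap L_1}n(K)\Big|\qquad\text{and}\qquad 2q'\le2q-j .$$
Consequently
$$\kappa=2(p+q-p'-q')+2g\ \ge\ 2(p-p')+j+2g.$$
Since $p'\le l$, we get $j<\Lambda$. Hence each $\partial Q\cap L_1$ is a union of blocks.

At most $2(p-p')$ blocks share their component of $F'$ with another block. Of the remaining blocks, at most $j$ share it with an added circle, and at most $g$ lie on a component of positive genus. So all but at most $\kappa<N$ blocks are boundaries of planar components of $F'$. Some copy of $L_*$ has no exceptional block, contradicting Proposition 5. This proves Theorem A. ∎

## 5. Proof of Theorem B

From now on all surfaces lie in $B^4$.

Let $\zeta\subset S^3\setminus L$ be an unknot and let $J$ be a knot. *Infection along $\zeta$ by $J$* replaces a tubular neighbourhood of $\zeta$ by the exterior $X(J)$. The meridian and longitude of $J$ are glued to the longitude and meridian of $\zeta$, respectively. The ambient manifold is again $S^3$, and $L$ becomes a new link. One can infect along all components of an unlink at once.

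### 5.1 Infection along null-homotopic curves

The next lemma is the method of Cochran, Friedl and Teichner [CFT], who treat slice discs. We include the proof for general surfaces. It uses two theorems of Freedman:

* a compact contractible $4$-manifold with boundary $S^3$ is homeomorphic to $B^4$ [FQ];
* an untwisted Whitehead double of a boundary link bounds locally flat discs whose exterior has free fundamental group [Fr, FT].

**Lemma 6.** *Let $L$ bound $F$, and let $\delta\subset S^3\setminus L$ be an unknot that is null-homotopic in $B^4\setminus F$. Then any infection of $L$ along $\delta$ bounds a locally flat surface homeomorphic to $F$. Other curves in $S^3\setminus(L\cup\delta)$ that were null-homotopic in the surface complement remain so.*

*Proof.* Let $C$ be a regular neighbourhood of a generically immersed disc for $\delta$ in $B^4\setminus F$, with $q\ge1$ double points [FQ, Chapter 8]. Then $C\cong\natural^qS^1\times B^3$. In its standard diagram, $\partial C$ is zero surgery on the Whitehead doubles of $q$ meridians of $\delta$ [GS, Chapter 6]. The zero framing of $\delta$ in this diagram agrees with its zero framing in $S^3$, since both longitudes are null-homologous in the complement of the immersed disc.

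Replace the neighbourhood of $\delta$ in $\partial C$ by $X(J)$. The result is zero surgery on the Whitehead double of $q$ untwisted parallel copies of $J$. These copies form a boundary link. So the result is $\partial C'$ for a slice disc exterior $C'$ with free fundamental group.

Collapsing $X(J)$ to a solid torus gives a surjection $\pi_1\partial C'\to\pi_1\partial C=\pi_1C$. Its kernel is perfect. Indeed, $\delta$ is null-homotopic in $\partial C$, so the corresponding cover is obtained from the universal cover of $\partial C$ by replacing solid tori with homology solid tori. A perfect group maps trivially to a free group. Hence $\pi_1\partial C'\to\pi_1C'$ factors through $\pi_1C$.

Let $B'$ be obtained from $B^4$ by replacing $C$ with $C'$. Its boundary is $S^3$, and $F\subset B'$ is bounded by the infected link. By the factorization and van Kampen's theorem, there are homomorphisms
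$$\pi_1(B^4\setminus F)\to\pi_1(B'\setminus F),\qquad \pi_1B^4\to\pi_1B',$$
compatible with the inclusions of the part outside $C$.

The first homomorphism proves the assertion about other curves. The second shows that $\pi_1(B^4\setminus C)$ dies in $B'$. The group $\pi_1C'$ is normally generated by the meridians of the slice discs, which lie in the frontier of $C'$, so it dies too. Thus $B'$ is simply connected. Since $\chi(B')=1$, it is contractible, and hence homeomorphic to $B^4$. ∎

### 5.2 The pattern

Let $\Sigma(L)$ be the double branched cover of a link $L$, and put $r(L)=\dim H^1(\Sigma(L);\mathbb F_3)$. The space of Fox $3$-colourings of $L$ has dimension $r(L)+1$.

Consider a link $L_0$ together with an unlink of curves $\eta_i,\eta_i',\delta_j$ in its complement, each having total linking number zero with $L_0$. An *admissible infection* uses an arbitrary knot along each $\delta_j$, and a knot $J_i$ and its mirror image along $\eta_i$ and $\eta_i'$. We only use invertible knots, so their orientations do not matter. Call a colouring $\varphi$ of $L_0$ *balanced* if
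$$\varphi(\delta_j)=1\ \text{ for all }j,\qquad \varphi(\eta_i)=1\iff\varphi(\eta_i')=1\ \text{ for all }i.$$

**Proposition 7.** *There are such data, and a connected surface $F_0$ for $L_0$, with the following properties.*

1. *Every admissible infection of $L_0$ bounds a locally flat surface homeomorphic to $F_0$.*
2. *$r(L_0)\ge b_1(F_0)+4$.*
3. *For every surjective colouring $\varphi$ of $L_0$, the colouring $\lambda\circ\varphi$ is unbalanced for some endomorphism $\lambda$ as in* (G4).

*One can arrange either that $L_0$ is a knot or that $F_0$ is planar.*

*Proof.* **Spheres.** Fix a pair from Corollary 2, and choose $g_i$ with $w_i=g_iw_i'g_i^{-1}$ in $\Pi$. Take a $2$-sphere with disjoint discs $\Delta_i$ and $\Delta_i'$. Puncture $\Delta_i$ once for each letter of $w_i$, and $\Delta_i'$ once for each letter of $w_i'$.

Send the standard loops in $\Delta_i$ to the letters of $w_i$. Send those in $\Delta_i'$ to the $g_i$-conjugates of the letters of $(w_i')^{-1}$. The product of these images is $1$, so this defines a homomorphism $h_i$ from the group of the punctured sphere to $\Pi$.

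Realize $h_i$ by a map to a wedge of three circles, sending a small circle about each puncture homeomorphically onto one of them. The transverse preimage of one interior point from each circle contains disjoint arcs that pair off the punctures. Join these arcs to the base point by disjoint paths. The two loops about the ends of an arc, based along its path, map to $n$ and $n^{-1}$ for some meridian $n$. These loops generate the group of the punctured sphere.

Now let $O\subset S^4$ be as in §4.2. Take a trivial link of small $2$-spheres near the base point, split from $O$, with one sphere for each $i$. For each arc above, push a finger of the $i$-th sphere through $O$, along a path determining the meridian $n$. Call the resulting spheres $A_i$, and their union $A$. Ignoring $O$, they still form a trivial link. Choose tubular neighbourhoods $A_i\times D^2$ that meet $O$ in fibres.

Before the finger moves, the group of the complement contains $\Pi$ as a free factor, and deleting the guiding paths does not change this group. We thus get a homomorphism
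$$\iota:\Pi\to\pi_1\big(S^4\setminus(O\cup A)\big).$$
Near each finger the meridians of $O$ and $A_i$ commute. So in a pushoff of $A_i\setminus O$, the loops about the finger's two punctures represent $\iota(n)^{\pm1}$. We may therefore identify $A_i\setminus O$ with the punctured sphere above so that its pushoff induces $\iota\circ h_i$.

**The ball.** Delete from $S^4$ the balls $\Delta_i\times D^2$ and $\Delta_i'\times D^2$, together with a neighbourhood of a star that joins them to the base point and misses $O\cup A$. What remains is $B^4$. In it, $O$ becomes a union $F$ of three planar surfaces, and $A_i$ becomes an annulus disjoint from $F$. The ends $\eta_i,\eta_i'$ of these annuli form an unlink.

The boundary of $F$ is an unlink $U$ with one component for each puncture, say $k$ in all. Its group is free on the standard loops $y_1,\dots,y_k$, oriented as positive meridians. Each $y_j$ is labelled by a letter $m_j\in S$. Choose the arcs of the star to run along the pushoffs of the spheres, modifying the arc to $\Delta_i'$ by $\iota(g_i)^{-1}$. Then $y_j$ represents $\iota(m_j)$ in the complement of $F$ and the annuli. Under the surjection $y_j\mapsto m_j$ onto $\Phi$, the suitably oriented curves $\eta_i,\eta_i'$ represent the conjugacy classes of $w_i,w_i'$.

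**Bands.** We claim that two components of a link can be joined by a band so that $r$ increases by at least one.

The square knot is a band sum of the two-component unlink, and the associated ribbon disc has the trefoil group. So all $9$ Fox $3$-colourings of the unlink extend over the disc. Remove a small ball that meets both components, misses the band, and leaves a trivial tangle in its complement. The $27$ Fox $3$-colourings of the square knot restrict three-to-one onto the $9$ colourings of the two arcs in the small ball.

The complementary ball thus contains a trivial two-string tangle and a band, and each boundary colouring of that tangle extends in three ways after the band move. Inserting this ball in a given link proves the claim.

Attach such bands to $U$, in thin balls missing the $\eta_i$ and $\eta_i'$. Use $k-1$ bands to make a knot, or two bands to join the three components of $F$ into one planar surface. Let $L_0$ be the result, and let $F_0$ be the union of $F$ with the saddle cobordism in an added collar. If $\nu$ bands are used, then $\chi(F_0)=6-k-\nu$. Therefore
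$$b_1(F_0)=k+\nu-5,\qquad r(L_0)\ge k-1+\nu .$$
This proves (2).

**The curves $\delta_j$.** Take a small curve encircling each band. Also, whenever $m_j=m_{j'}$ with $j\neq j'$, take a curve representing $y_jy_{j'}^{-1}$, obtained by banding two small meridians together along their basing paths.

These curves bound disjoint thin discs that miss the $\eta_i$ and $\eta_i'$, so all the curves together form an unlink. All have linking number zero with $L_0$. Each $\delta_j$ is null-homotopic in the complement of $F_0$ and the annuli. For the first kind this happens in the collar, and for the second kind it follows from $\iota(m_j)=\iota(m_{j'})$.

**Proof of (1).** We use an annulus modification, as in Cochran and Davis [CD]. Replace a thin neighbourhood $(S^1\times D^2)\times I$ of the $i$-th annulus by $X(J_i)\times I$. Use the framing inherited from $A_i$, which is the zero framing at both ends. On the boundary, this infects by $J_i$ and its mirror image.

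The complement of the annuli has the same group as $S^4\setminus A$. This group is generated by the meridians of the annuli, and the longitudes of the $\eta_i$ are trivial in it. So the gluing kills the meridian of $J_i$, hence all of $\pi_1X(J_i)$, and hence the meridian of the annulus. The new $4$-manifold is simply connected, with Euler characteristic $1$ and boundary $S^3$. It is therefore homeomorphic to $B^4$.

It still contains $F_0$, and the $\delta_j$ are still null-homotopic in the complement of $F_0$. Now apply Lemma 6 to the $\delta_j$, one at a time.

**Proof of (3).** Suppose $\varphi$ is surjective and every $\lambda\circ\varphi$ is balanced. The groups of $U$ and $L_0$ both map onto the group of the saddle cobordism. The kernel of the second map is normally generated by the curves encircling the bands. So $\varphi$ extends over the cobordism and induces a surjective colouring of $U$.

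This colouring kills the elements $y_jy_{j'}^{-1}$ above, so it factors through a surjection $\psi:\Phi\to G$. Taking $\lambda=\mathrm{id}$ gives $\psi(w_i)=1\iff\psi(w_i')=1$. Taking all $\lambda$ of rank one gives $\bar\psi(w_i)=\pm\bar\psi(w_i')$. This contradicts Corollary 2. ∎

### 5.3 Constraints on homotopy-ribbon surfaces

Let $F'$ be a connected homotopy-ribbon surface for a link $L$. Let $W$ be the double cover of $B^4$ branched along $F'$, and put $d=\dim H^1(W;\mathbb F_3)$.

The map $\pi_1\Sigma(L)\to\pi_1W$ is onto. Hence $H^1(W;\mathbb F_3)$ injects into $H^1(\Sigma(L);\mathbb F_3)$, and $H_3(W;\mathbb F_3)=0$. Since $\chi(W)=1+b_1(F')$, we get
$$\dim H_2(W;\mathbb F_3)=b_1(F')+d\le b_1(F')+r(L).\tag{2}$$
Duality and the exact sequence $H_2(W,\partial W)\to H_1(\partial W)\to H_1(W)$ then give
$$r(L)\le b_1(F')+2d.\tag{3}$$

Two classes in $H^1(W;\mathbb F_3)$ determine, in the usual way, a homomorphism $\pi(F')\to D$ sending meridians to reflections. By Lemma 3(3) it lifts to a colouring of $F'$. The restriction of this colouring to $L$ is onto when the two classes are independent on $\Sigma(L)$. The same holds for its restriction to a connected summand of $L$.

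Suppose next that $L$ is an admissible infection of a link $L_0$. A colouring of $L$ maps each $\pi_1X(J)$ into $E$, since the infection curves have linking number zero. A nilpotent quotient of a knot group is cyclic. Hence colourings of $L$ correspond bijectively to colourings of $L_0$, with the same images. The same argument for Fox $3$-colourings gives $r(L)=r(L_0)$.

The following signature argument follows Casson–Gordon [CG1], Gilmer [Gi] and Litherland [Lit].

**Lemma 8.** *Fix $L_0$, its infection curves, and an integer $h$. There is an admissible infection $L$ such that every colouring of $L$ that extends over a connected homotopy-ribbon surface with $b_1\le h$ is balanced.*

*Proof.* Let $X$ be a compact oriented $4$-manifold with a homomorphism $\pi_1X\to E$, and let $\widetilde X$ be the induced $27$-fold cover. Put
$$s(X)=\operatorname{sign}\widetilde X-27\operatorname{sign}X .$$
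By Novikov additivity and multiplicativity of the signature of closed manifolds, $s(X)$ depends only on $\partial X$ and its cover. There are finitely many homomorphisms $\pi_1\Sigma(L_0)\to E$. So there is a constant $s_0$ such that $|s(X)|\le s_0$ whenever $\partial X=\Sigma(L_0)$.

Number the pairs $\{\eta_i,\eta_i'\}$ and the single curves $\delta_j$ in one list, indexed by $n\geq 1$. For the $n$-th entry use the connected sum of $3^n\Lambda$ trefoils, where
$$72\Lambda>s_0+54\,(h+r(L_0)).$$

Suppose $\varphi$ extends over a surface $F'$ as in the statement. It induces a homomorphism $\pi_1W\to E$. The module $\mathbb F_3[E]$ has a filtration with $27$ trivial one-dimensional quotients, so $b_2(\widetilde W)\le27\dim H_2(W;\mathbb F_3)$. By (2),
$$|s(W)|\le54\,(h+r(L_0)).$$

For each infecting knot $J$, choose a $4$-manifold $Y_J$ bounded by zero surgery on $J$, over which the abelianization map to $\mathbb Z$ extends. The signature of its threefold cyclic cover differs from $3\operatorname{sign}Y_J$ by $\pm2\sigma_J(e^{2\pi i/3})$, where $\sigma_J$ is the Levine–Tristram signature [CG1, §3]. For a sum of $m$ trefoils this is $\pm4m$.

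Each infection curve $\zeta$ has two lifts to $\Sigma(L_0)$. Glue a copy of $Y_J$ to $\Sigma(L_0)\times I$ at each lift, identifying the surgery solid torus with a neighbourhood of the lift. This gives a cobordism $C$ from $\Sigma(L_0)$ to $\Sigma(L)$, over which the homomorphism to $E$ extends.

In $C$ and in its cover, the rational first homology of each gluing solid torus injects into that of the attached piece. By the Mayer–Vietoris sequence, signatures add. If $\varphi(\zeta)=1$, the two copies of $Y_J$ contribute nothing to $s(C)$. Otherwise each is covered by nine copies of its threefold cover, and together they contribute $\pm72m$. Therefore
$$s(C)=72\Lambda\sum_n c_n3^n,\qquad |c_n|\le2 .$$
If $\varphi$ is unbalanced, some $c_n$ equals $\pm1$. The sum is then nonzero, because its first nonzero coefficient is not divisible by $3$. So $|s(C)|\ge72\Lambda$.

Gluing $C$ to $W$ now gives a manifold with boundary $\Sigma(L_0)$ and $|s|>s_0$, a contradiction. ∎

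### 5.4 Conclusion

**Part (1).** Take the version of Proposition 7 in which $L_0=K_0$ is a knot, and let $g_0$ be the genus of $F_0$. Apply Lemma 8 to the connected sum of $N$ copies of $K_0$, with all their infection curves and with $h=2N(g_0+1)$.

The resulting knot $K$ is a connected sum of $N$ admissible infections of $K_0$. Hence $g_4^{\rm top}(K)\le Ng_0$ and $r(K)\ge N(2g_0+4)$.

Suppose $K$ bounds a homotopy-ribbon surface $F'$ of genus less than $N(g_0+1)$. By (3), $d>N$. So the subspace
$$H^1(W;\mathbb F_3)\subset\bigoplus_{1}^{N}H^1(\Sigma(K_0);\mathbb F_3)$$
projects with rank at least two to some summand. There is therefore a colouring $\varphi$ of $F'$ whose restriction to that copy of $K_0$ is surjective.

Every $\lambda\circ\varphi$ is also a colouring of $F'$, so it is balanced by Lemma 8. This contradicts Proposition 7(3).

**Part (2).** Take the version of Proposition 7 in which $F_0$ is planar, and apply Lemma 8 with $h=b_1(F_0)$. The resulting link bounds a locally flat connected planar surface.

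A homotopy-ribbon connected planar surface for it would have $b_1=h$, and hence $d\ge2$ by (3). It would then carry a colouring that is surjective on the boundary. Lemma 8 and Proposition 7(3) give the same contradiction as before. ∎
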